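\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Sharpness and location of the quantum phase transition in the one-dimensional commensurate Frenkel--Kontorova model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the commensurate quantum Frenkel--Kontorova chain has exactly one pinned--sliding transition for every potential strength $K>0$. Below a critical Planck constant $\hbar_c(K)$, the energy gap is bounded below uniformly in the length $N$, coordinate correlations decay exponentially, and the single-particle entanglement is bounded. Above it, the gap closes, the mean-square displacement grows like $\ln N$, and the entanglement grows like $\ln\ln N$. The transition occurs when the lowest band of a single particle has width of order one. This gives $\hbar_c=8\sqrt K/(\ln K-\frac12\ln\ln K+O(1))$ at large $K$. Also $\hbar_c>8\pi$ for all $K$, which corrects the numerical estimate $\hbar_c(5)\approx13$.
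\end{abstract}

\section{Introduction}

The Frenkel--Kontorova (FK) model is a harmonic chain in a periodic potential. It is used for adsorbed layers, friction and Josephson arrays \cite{BK}. When the two periods agree, the classical chain is pinned by any nonzero potential. The question is whether, and where, zero-point motion releases it.

Ma, Wang, Xu, Wei and Kais \cite{Ma} studied this question by the density-matrix renormalization group. From the entanglement, coordinate correlation, ground state energy and gap of finite chains, they inferred a transition at $\hbar_c\approx13$ for $K=5$. Other simulations are in \cite{Chung,KM}. Sine-Gordon field theory predicts a Berezinskii--Kosterlitz--Thouless transition, at $\hbar=8\pi$ for small $K$, with a universal jump of the stiffness \cite{Col,AGG,NK}.

The closest theorems concern classical models on the square lattice. Fr\"ohlich and Spencer proved that a rough phase exists \cite{FS}; see also \cite{AHPS}. Lammers proved that integer heights have either exponential decay or logarithmic fluctuations \cite{Lam}. A recent preprint of OpenAI shows that the effective temperature of the discrete Gaussian model is either zero or at least $8\pi$, and identifies its scaling limit \cite{OAI}. These two dichotomies assume integer heights and invariance under right-angle rotations. The path integral of the quantum chain has neither property, and we know of no earlier proof of its transition.

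Here we prove that the transition exists and has no intermediate phase, and we locate it up to a constant factor for all $K$ and asymptotically for large $K$. The basic tools are the correlation inequalities of \cite{Gin,FP,RSD}. Proposition~\ref{jump} is the counterpart for the chain of the alternative in \cite{OAI}, which also rests on free blocks and these inequalities. The main new steps are a proof of the gap that uses no rotational symmetry, an energy comparison between free and fixed ends, and a reduction of the transition line to a one-particle problem.

\section{Quantum FK model}

We use the dimensionless variables of \cite{Ma}, write $\hbar$ for the effective Planck constant, and include both end springs:
\[
H_N=\sum_{i=1}^N\Big(\frac{P_i^2}{2}-K\cos U_i\Big)+\frac12\sum_{i=0}^N(U_{i+1}-U_i)^2,
\]
with $P_i=-i\hbar\,\partial/\partial U_i$ and $U_0=U_{N+1}=0$. Let $E_N$ be the ground state energy and $\Delta_N$ the gap. In the ground state, let $S_i$ be the von Neumann entropy of particle $i$, and put
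\[
S_E=\frac1N\sum_iS_i,\qquad \sigma_N^2=\frac1N\sum_i\av{U_i^2}.
\]
Constants $c,C>0$ may depend on $\hbar$ and $K$, but never on $N$. We write $f\asymp g$ for $cg\le f\le Cg$.

Removing the two end springs gives the \emph{free chain}, which is invariant under a common shift by $2\pi$. Its lowest energy on Bloch functions with multiplier $e^{2\pi iq}$ is $E_N^0+\hbar^2q^2/(2M_N)+O(q^4)$. This defines the effective mass $M_N$, which equals $N$ at $K=0$. In the spirit of Kohn's criterion for conduction \cite{Kohn}, set
\[
\hbar_*=\inf_N\hbar\sqrt{N/M_N},\qquad r=\hbar_*^2/\hbar .
\]

The semigroup $e^{-tH/\hbar}$ is represented by paths $u_i(t)$ with weight
\[
\exp\Big\{-\frac1\hbar\int\sum_i\Big[\tfrac12\dot u_i^2+\tfrac12(u_{i+1}-u_i)^2-K\cos u_i\Big]dt\Big\}.
\]
For the fixed chain we set $u=0$ outside the chain and outside a long time interval. Ground state expectations are limits as the interval grows. A \emph{block} $L\times T$ consists of $L$ particles during a time $T$, with all boundaries free, modulo the common shift.

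After discretizing time, and adding a vanishing confining term for blocks, these measures become limits of measures
\[
\exp\Big[-\mathcal Q(u)+\sum_\alpha z_\alpha\cos Z_\alpha(u)\Big]du .
\]
Here $\mathcal Q$ is a positive quadratic form, $z_\alpha\ge0$, and the letter $Z$ always denotes a linear functional. A \emph{stiffening} is any of the following operations:
\begin{itemize}
\item increasing $\mathcal Q$ or the $z_\alpha$;
\item constraining a linear functional to $0$ or to $2\pi\mathbb Z$;
\item as a last step, multiplying by a nonnegative positive definite function.
\end{itemize}

\begin{lemma}[\cite{Gin,FP,RSD}]\label{ineq}
(a) $\av{\cos Z}\ge0$. Stiffening increases $\av{\cos Z}$ and decreases $\av{e^Z}$ and $\av{Z^2}$.

(b) Let $\phi(x)$ be $\av{e^{xZ}}$, or $\av{\cos xZ}$, or the density of $Z$ at $x$ divided by its value at $0$. Then $\phi(kx)\ge\phi(x)^{k^2}$ for integers $k$. In particular $\av{e^Z}\ge e^{\av{Z^2}/2}$ and $\av{\cos Z}\ge e^{-\av{Z^2}/2}$.
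\end{lemma}

\begin{proof}
Expansion in the $z_\alpha$ gives $\av{\cos Z}\ge0$. Write two independent copies as $u=a+b$ and $u'=a-b$. Their joint density is proportional to
\[
\exp\Big[-2\mathcal Q(a)-2\mathcal Q(b)+2\sum_\alpha z_\alpha\cos Z_\alpha(a)\cos Z_\alpha(b)\Big],
\]
a positive semidefinite kernel in $(a,b)$. The differences of $\cos Z$ and of $\cosh Z$ between the copies are $-2\sin Z(a)\sin Z(b)$ and $2\sinh Z(a)\sinh Z(b)$. So every $\cos Z'$ is positively correlated with $\cos Z$ and negatively with $\cosh Z$. A stiffening multiplies the measure by a positive superposition of cosines, or is a limit of such operations. This proves (a).

Integrate the kernel against $e^{xZ(a)+yZ(b)}$, or $e^{ixZ(a)-iyZ(b)}$, or $\delta(2Z(a)-x)\delta(2Z(b)-y)$. This shows that $\phi(\frac{x+y}2)\phi(\frac{x-y}2)$ is a positive semidefinite kernel. Cauchy--Schwarz gives $\phi(x+y)\phi(x-y)\ge\phi(x)^2\phi(y)^2$, and induction gives (b). For the last assertion take $x=1/k\to0$.
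\end{proof}

For blocks we apply the lemma only to observables invariant under the shift of each block. Comparison with $K=0$ gives
\begin{equation}\label{gauss}
\av{e^Z}\le\exp\Big[\frac\hbar2\sum_i\int(a_i^2+b_i^2)\,dt\Big]
\quad\text{for}\quad Z=\sum_i\int\big[a_i\,du_i+b_i(u_{i+1}-u_i)\,dt\big].
\end{equation}

Let $v(L,T)$ be the variance of the displacement of the centre of mass across a block. Gluing two blocks in time is a stiffening, so $v$ is subadditive in $T$. Perturbation theory for the isolated lowest Bloch eigenvalue gives $v(L,T)/T\to\hbar/M_L$. Hence
\begin{equation}\label{inf}
r=\inf_{L,T}\,L\,v(L,T)/T .
\end{equation}
Lowering $\hbar$ and raising $K$ are stiffenings. So $\hbar_*$ is nondecreasing in $\hbar$ and nonincreasing in $K$. As an infimum of continuous functions, it is upper semicontinuous.

\section{Results and discussions}

\begin{theorem}
For every $K>0$ there is $\hbar_c(K)\in(8\pi,\infty)$, nondecreasing in $K$, with the following properties.
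\begin{enumerate}
\item[(i)] If $\hbar<\hbar_c$, then $\hbar_*=0$ and, for all $N$,
\[
\Delta_N\ge c,\qquad 0\le\av{U_iU_j}\le Ce^{-c|i-j|},\qquad S_E\le C .
\]
\item[(ii)] If $\hbar\ge\hbar_c$, then $\hbar_*\ge8\pi$. If $\hbar>\hbar_c$, then for large $N$
\[
\Delta_N\le CN^{-1/2},\qquad \sigma_N^2\asymp\ln N,\qquad S_E\asymp\ln\ln N .
\]
\item[(iii)] At $\hbar=\hbar_c$ we have $8\pi\le\hbar/\sqrt{M_1}\le C_0$, with $C_0$ an absolute constant. As $K\to\infty$,
\[
\hbar_c(K)=\frac{8\sqrt K}{\ln K-\frac12\ln\ln K+O(1)} .
\]
\end{enumerate}
\end{theorem}

We define $\hbar_c=\inf\{\hbar:\hbar_*>0\}$. Section~\ref{ent} reduces the entanglement to $\sigma_N$, and Section~\ref{mass} proves the jump of $\hbar_*$. Sections~\ref{corr} and~\ref{gap} complete (i) and (ii). Section~\ref{line} proves that $\hbar_c$ is finite and satisfies (iii).

\subsection{Entanglement}\label{ent}

Comparison with the harmonic chain gives, for $N\ge2$,
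\begin{equation}\label{mom}
\av{U_i^2}\le C\ln N,\qquad\av{U_i^4}\le C\ln^2N,\qquad\av{(U_{i+1}-U_i)^2}\le C .
\end{equation}

\begin{proposition}\label{entropy}
We have $S_E\le\ln\sigma_N+C$. If $\sigma_N^2\ge c\ln N$, then $S_E\ge c'\ln\ln N-C$.
\end{proposition}

\begin{proof}
With $\epsilon_\alpha$ the excitation energies, the sum rules are
\[
\sum_\alpha|\av{\alpha|P_i|0}|^2/\epsilon_\alpha=\tfrac12,\qquad
\sum_\alpha\epsilon_\alpha|\av{\alpha|P_i|0}|^2\le\tfrac12\hbar^2(2+K).
\]
So $\av{P_i^2}\le C$. Gaussian states maximize entropy at given second moments, whence $S_i\le1+\frac12\ln(\av{U_i^2}\av{P_i^2}/\hbar^2)$. Jensen's inequality gives the upper bound.

Let $n_i$ be the integer nearest to $U_i/2\pi$. For $k\ge0$ the potential is symmetric about $a=(2k+1)\pi$. Given $|a-u|$, the signs of $a-u$ form an Ising ferromagnet with plus boundary conditions. Griffiths' inequality gives $\mathbb P(n_i=k)\ge\mathbb P(n_i=k+1)$. By symmetry, $\mathbb P(n_i=k)\le1/(2|k|+1)$ for all $k$.

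Holevo's bound shows that $S_i$ is at least the mutual information of $n_i$ and $n_{i+1}$. By \eqref{mom}, $n_i-n_{i+1}$ has bounded entropy. Hence $S_i\ge\av{\ln(2|n_i|+1)}-C$. For a uniformly chosen $i$, \eqref{mom} and the Paley--Zygmund inequality give $U_i^2\ge\sigma_N^2/2$ with probability bounded below.
\end{proof}

\subsection{Effective mass}\label{mass}

Fix a rational aspect ratio $A>0$, and put $\theta=\max(\hbar/A,\,rA)$. By the choice of $A$, we can make $\theta$ arbitrarily close to $\hbar_*$.

Let $D$ be a finite union of rectangles in the unit square. Magnify it by $L$ in space and $AL$ in time, and give it free boundaries. For a bounded, piecewise smooth vector field $f$ on $D$, define $Z_L$ as in \eqref{gauss}, with
\[
a_i(t)=\int_{(i-1)/L}^{i/L}f_2\Big(x,\frac t{AL}\Big)dx,\qquad
b_i(t)=\frac1{AL}f_1\Big(\frac iL,\frac t{AL}\Big).
\]
Suppose $f$ is a divergence-free unit flow that enters uniformly through one horizontal boundary segment and leaves uniformly through another. Then summation by parts shows that $Z_L$ is the difference of the averages of $u$ on the two segments.

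\begin{lemma}\label{hom}
Let $I=\iint_D(\hbar A^{-1}f_1^2+rAf_2^2)$. As $L\to\infty$,
\[
\limsup\ln\av{e^{xZ_L}}\le x^2I/2,\qquad\limsup\av{Z_L^2}\le I .
\]
\end{lemma}

\begin{proof}
Tile the region by blocks $n\times T$ of fixed size. Replace $a,b$ by constants on each tile and the springs to its right, and by zero on the leftover boundary layer. The squared $L^2$ error tends to zero, so \eqref{gauss} and H\"older's inequality let us ignore it.

Cut the tiles apart, and replace the elongation of each spring between tiles by an independent white noise. The original measure is a stiffening of this one. There are now $O(L^2)$ independent symmetric contributions of size $O(1/L)$, with finite exponential moments. So the logarithmic moment generating function is $x^2/2$ times the total variance, plus $o(1)$.

Within a tile, the $a$ and $b$ parts are uncorrelated by left--right symmetry. The $a$ part has variance $(nv(n,T)/T)\sum\int a_i^2$. The $b$ parts have variance at most $\hbar\sum\int b_i^2$. Optimizing with \eqref{inf} proves the first bound. The second follows from Lemma~\ref{ineq}(b).
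\end{proof}

In the block $L\times AL$, let $X$ be the average of $u$ at the initial time. Put $F_L(q)=\av{\cos qX}$ for $q\in\mathbb Z$, and $F_L=F_L(1)$. Expansion in $K$ shows that $F_L>0$.

We next compare two scales. In the middle ninth of the unit square, choose $J\asymp k^2/d^2$ squares of the grid of mesh $1/k$, spaced $d/k$ apart, with $k\gg d\ge5$. Let $D$ be their complement. In the block $kL\times AkL$, each small square is a block $L\times AL$.

Cut out the $j$th small block. Reattach it by a single spring between its initial average and the average $Y_j$ of the path ends facing its initial side. The uncut block is a stiffening of this system, whatever the spring constant. By Poisson summation, integrating out the small block leaves a positive weight proportional to $p(Y_j)$, where
\[
p(y)=\sum_{q\in\mathbb Z}F_L(q)\,\zeta^{q^2}e^{iqy}
\]
and $\zeta\in(0,1)$ is at our disposal. With $V=\max_j\av{(X-Y_j)^2}_D$, we get
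\begin{equation}\label{rec}
F_{kL}\ge\frac{\av{\cos X\prod_jp(Y_j)}_D}{\av{\prod_jp(Y_j)}_D}\ge\frac{J\zeta F_L\,e^{-V/2}}{p(0)^J}.
\end{equation}
For the second inequality, note that all terms in the Fourier expansion of the numerator are nonnegative. Keep the terms $\zeta F_L\av{\cos(X-Y_j)}_D$ and use Lemma~\ref{ineq}(b).

To bound $V$, take a unit flow from the bottom of the unit square to the bottom of square $j$. Choose it radial, of size $1/(2\pi\rho)$, at distances $2/k<\rho<1/4$ from the centre of that square. Take it $O(k)$ nearer in and $O(1)$ farther out. Divert it around every other small square by cutting off its stream function, minus the central value, in the threefold enlargement of that square. A square at distance $\rho$ adds $O(k^{-2}\rho^{-2})$ to $\iint|f|^2$. Lemma~\ref{hom} gives, with absolute constants,
\begin{equation}\label{V}
\limsup_{L\to\infty}V\le\theta\Big[\Big(1+\frac C{d^2}\Big)\frac{\ln k}{2\pi}+C\Big].
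\end{equation}

\begin{proposition}\label{jump}
Either $\hbar_*=0$ or $\hbar_*\ge8\pi$.
\end{proposition}

\begin{proof}
Suppose $0<\hbar_*<8\pi$. Choose $A,d$ with $\theta(1+C/d^2)<8\pi$. By \eqref{V}, we can fix $k$ such that $Je^{-V/2}\ge8$ for all large $L$.

Let $Y$ be the displacement of the centre of mass across a block $L\times RL$, with $R>2A$ an integer. By \eqref{inf} and Lemma~\ref{ineq}(b), $\av{e^{xY}}\ge e^{x^2rR/2}$. Lemma~\ref{hom} gives the matching upper bound in the limit. Thus $Y$ tends in law to a Gaussian of variance $rR$. Cutting off a block $L\times AL$ at each end gives
\[
F_L(q)^2\le\av{\cos qY}\longrightarrow e^{-q^2rR/2}.
\]
Since $r>0$ and $R$ is arbitrary, $F_L(q)\to0$ for every $q\neq0$.

With $\zeta=1/2$ we get $p(0)\to1$. Then \eqref{rec} gives $F_{kL}\ge2F_L$ for all large $L$, contradicting $0<F_L\le1$.
\end{proof}

The set $\{\hbar_*=0\}=\{\hbar_*<8\pi\}$ is therefore open. This proves the assertions about $\hbar_*$ in (i) and (ii).

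When $\hbar_*=0$, a large block sits close to a single well. To state this, let $X_0$ be the average of $u$ over the block and $X_1,\dots,X_4$ its averages over the four sides. Let $m$ be the integer nearest to $X/2\pi$, and put $\xi_s=X_s-2\pi m$ and $|\xi|=\max_s|\xi_s|$.

\begin{lemma}\label{well}
Suppose $\hbar_*=0$. For every $\varepsilon>0$ there are blocks of arbitrarily large integer duration with $\av{|\xi|^2}\le\varepsilon$ and with $\av{e^{72|\xi|}}$ bounded by an absolute constant.
\end{lemma}

\begin{proof}
Each $X_s-X$ has the form $Z_L$ with $|f_1|,|f_2|\le1$, and $\theta$ can be made arbitrarily small. By Lemma~\ref{hom}, it suffices to make $F_L$ close to $1$.

Put $c_1=1/(2e^3)$ and $d=5$, and take $k$ so large that $c_1\sqrt J\ge2$. Then take $\theta$ so small that $e^{-V/2}\ge1/2$ for large $L$. With $\zeta=\min(J^{-1/2},1/(JF_L))$ we have $p(0)\le1+2/J+3/J^2$. So \eqref{rec} gives
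\[
F_{kL}\ge c_1\min(\sqrt J\,F_L,\,1).
\]
Along $L=L_0k^n$, therefore, $F_L\ge c_1$ eventually.

Now use the first inequality of \eqref{rec} with $\zeta=J^{-1/2}$, so that $p(y)=1+2\zeta F_L\cos y+O(J^{-2})$. The denominator is at least $1$, so replacing every $Y_j$ by $X$ changes the ratio by at most $C_J\sqrt V$. Positivity of Fourier coefficients gives $\av{p(X)^J}_D\ge(2\pi)^{-1}\int_{-\pi}^{\pi}p^J$. Hence, for $0<\eta<1$,
\[
1-F_{kL}\le\frac{\eta^2}2+\frac{4\pi}\eta\left(\frac{\max_{\eta\le|y|\le\pi}p}{\min_{|y|\le\eta/2}p}\right)^{J}+C_J\sqrt V .
\]
The middle term is $O(e^{-c(\eta)\sqrt J})$. Choose $\eta$, $k$, $\theta$ and $L$, in this order.
\end{proof}

\subsection{Coordinate correlation}\label{corr}

Throughout this subsection $\hbar_*=0$. We first bound the response to a weak force. We then show that a long cluster on which $u$ has constant sign would produce a larger response.

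Tile space-time by copies $B$ of a block from Lemma~\ref{well}, regarded as the vertices of $\mathbb Z^2$. Call a finitely supported real function $h$ on blocks \emph{admissible} if
\[
\Big|\sum_Bh_Bm_B\Big|\le\sum_e|\nabla_em|
\]
for every finitely supported integer function $m$. The sum on the right is over edges.

\begin{lemma}\label{resp}
For a suitable block, every admissible $h$ satisfies, in the fixed chain,
\[
\Big\langle\exp\sum_Bh_BX_0(B)\Big\rangle\le\exp\Big(C\sum_Bh_B^2\Big).
\]
\end{lemma}

\begin{proof}
Enlarge the domain to a rectangle of blocks and cut the blocks apart. Join facing side averages by springs of strength $\kappa\ge1$, and join the outer sides to $0$ in the same way. If the duration is at least $\kappa\hbar$, Cauchy--Schwarz shows that the original measure is a stiffening of this one. It therefore suffices to bound $\Xi(h)/\Xi(0)$, where
\[
\Xi(h)=\sum_m\int\prod_B\nu(d\xi_B)\,e^{h_B(2\pi m_B+\xi_{B,0})}\prod_ee^{-\kappa(2\pi\nabla_em+x_e)^2/2}.
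\]
Here $\nu$ is the law of $\xi$, and $x_e$ is the difference of the two components of $\xi$ facing each other across $e$. Outside the rectangle $m=\xi=0$. We allow complex changes of modulus at most $1$ in two of the $h_B$. Then $|h_B|\le6$ and $|\sum h_Bm_B|\le3\sum|\nabla_em|$.

Factor out the numbers $\int e^{h_B\xi_0}d\nu$, which are within $1/2$ of $1$ for small $\varepsilon$. Write each edge factor as $\mathbf 1_{\nabla_em=0}+g(\nabla_em,x_e)$ and expand. Group the edges carrying $g$ into polymers, two edges being adjacent if they share a vertex or a face. The restriction of $\nabla m$ to a polymer is curl-free. It is thus the gradient of a function supported in the bounding rectangle of the polymer, and the sum factorizes over polymers.

Put $R(x)=\sum_{n\in\mathbb Z}|g(n,x)|e^{6\pi|n|}$. This function is continuous, $R(x)\le Ce^{3|x|}$, and $R(0)\to0$ as $\kappa\to\infty$. Split the edges into four matchings and apply H\"older's inequality. A polymer with $n$ edges then has weight at most $\delta^n$ in modulus, where
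\[
\delta=\max_{e=BB'}\big\|4e^{6|\xi_B|+6|\xi_{B'}|}R(x_e)\big\|_{L^4}.
\]
By Lemma~\ref{well} and uniform integrability, $\delta\to4R(0)$ as $\varepsilon\to0$. Choose $\kappa$ large and then $\varepsilon$ small.

For small $\delta$, the Koteck\'y--Preiss theorem \cite{KP} expresses the logarithm of the polymer partition function as an analytic sum over connected families of polymers. The families through a given edge with total size at least $n$ contribute at most $e^{-n}$ in absolute value. A family depends on $h_B$ only if its bounding rectangle contains $B$. Cauchy's estimate now gives $|\partial_B\partial_{B'}\ln\Xi|\le Ce^{-c|B-B'|}$ at every admissible $h$. Since $\Xi$ is even, Taylor's formula along the segment from $0$ to $h$ completes the proof.
\end{proof}

We use the Edwards--Sokal representation \cite{ES}, in a continuous form similar to \cite{Lupu}. Given the paths, place \emph{rungs} between lines $i$ and $i+1$ at Poisson rate $(2/\hbar)\max(u_iu_{i+1},0)$. Points are connected across rungs and along time intervals on which $u\ne0$. The components are the \emph{clusters}. Apart from requiring equal signs across rungs, the joint weight depends only on $|u|$ and the rungs. Given these, the signs of the clusters are therefore independent and symmetric. The \emph{content} of a set is $\sum_i\int|u_i|\,dt$ over that set.

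A \emph{cell} is a unit time interval, with integer ends, on one line. We identify cells with $\mathbb Z^2$ and use the maximum distance. A \emph{box} $Q$ is an $\ell\times\ell$ square of cells from a grid, with $\ell$ a multiple of both sides of the block. Let $Q^+$ be the concentric square of side $5\ell$. Call $Q$ \emph{thin} if some cluster meets $Q$, leaves $Q^+$, and has content less than $\Lambda\ell$ in $Q^+$.

\begin{lemma}\label{thin}
Given $\Lambda,\delta>0$, the following holds for all large $\ell$. If $\mathcal S$ is a set of boxes with disjoint $Q^+$, then all its boxes are thin with probability at most $\delta^{|\mathcal S|}$.
\end{lemma}

\begin{proof}
\emph{Step 1: regular cells.} Let $y_c$ be the H\"older-$\frac13$ seminorm of $u$ on the cell $c$, plus the oscillation of $u$ over $c$ and its eight neighbours. For every set $\mathcal A$ of cells,
\begin{equation}\label{reg}
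\Big\langle\exp\sum_{c\in\mathcal A}y_c\Big\rangle\le C^{|\mathcal A|}.
\end{equation}
To see this, consider the functionals $Z$ of level $n\ge0$ given by $\pm2^{n/3}$ times a dyadic increment of length $2^{-n}$ in $c$. Include $\pm\int_c(u_{i+1}-u_i)dt$ at level $0$. Let $y'_c$ be their supremum. By dyadic chaining, $y_c$ is at most a constant times the sum of $y'$ over the nine cells. Also $e^{\lambda y'_c}\le e^\lambda+\sum_Ze^{(\lambda+n)Z-n}$. Multiply over cells and apply \eqref{gauss} to each term. This proves \eqref{reg}, because $\sum_n2^ne^{-n}\exp[\hbar(\lambda+n)^22^{-n/3}]<\infty$.

Call $c$ \emph{faint} if $y_c\le C_1$ and $0<|u|<\eta$ at an end of $c$ or at the foot of a rung in $c$. The probability that $n$ given cells are faint is at most $\delta(\eta)^n$, where $\delta(\eta)\to0$ as $\eta\to0$. To check this, pass to a fixed fraction of the cells that lie on lines of one parity and are faint for the same reason.
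\begin{itemize}
\item Given the paths, such rungs occur independently, each with probability at most $4\eta(\eta+C_1)/\hbar$.
\item For ends, the expectation of $\prod e^{-u^2/\eta^2}$ increases when the other lines and all half-integer times are pinned to $0$. It then splits into factors at most $C\eta$.
\end{itemize}

Call a connected set $\mathcal A$ \emph{bad} if $\sum_{\mathcal A}y_c>C_1|\mathcal A|/4$ or more than a quarter of its cells are faint. Fix $C_1$ large and then $\eta$ small. Then disjoint sets $\mathcal A_j$ are all bad with probability at most $\exp(-10\sum|\mathcal A_j|)$. At most $(8e)^n$ connected sets of size $n$ contain a given cell. Let $\mathcal E_1(Q)$ be the event that $Q^+$ contains a bad set of at least $\ell$ cells. It occurs for all $Q\in\mathcal S$ with probability at most $(C\ell^2e^{-\ell})^{|\mathcal S|}$.

In a set that is not bad, at least half the cells are \emph{regular}: they have $y_c\le C_1$ and are not faint. A cluster enters a regular cell at a point where $|u|\ge\eta$. So it contains an interval in that cell, of a fixed length $\eta'>0$, on which $|u|\ge\eta/2$.

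\emph{Step 2: a narrow cluster is likely to stop.} Fix a point $z$. Let $R_j$ be the square of cells of radius $j$ about it, and $\mathcal C_j$ the set connected to $z$ within $R_j$. The \emph{front} consists of the cells at distance $j$ met by $\mathcal C_j$. Where $\mathcal C_j$ touches the top or bottom of $R_j$, call the next cell an \emph{exit}. Step $j$ is \emph{narrow} if the front has at most $C_2$ cells and $|u|\le C_2$ on the front and its neighbours, disregarding the interiors of exits.

Resample the paths inside the exits, and the rungs that touch the front or an exit and do not lie within $R_j$. Narrowness is unaffected. At a narrow step, the new paths are at most $C_2$ Brownian bridges with bounded ends. They are reweighted by a factor that is at most $1$, and is bounded below when they stay bounded. So, with probability at least some $c_2>0$, each new path has a zero and there are no new rungs. This \emph{stops} the cluster inside $R_{j+1}$.

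Both narrowness and stopping are determined within $R_{j+1}$. The indicator of not yet having stopped, times $(1-c_2)^{-n}$ with $n$ the number of narrow steps so far, is therefore a supermartingale. Given the outside of $R_\ell$, the probability that the steps $1\le j<\ell$ include $\ell/2$ narrow ones and no stop is at most $(1-c_2)^{\ell/2}$.

Let $\mathcal E_2(Q)$ be the event that this happens for some $z$ within $\ell$ cells of $Q$ whose time lies in $\eta'\mathbb Z$. Given the outside of $Q^+$, its probability is at most $C\ell^2(1-c_2)^{\ell/2}$.

\emph{Step 3: thinness implies $\mathcal E_1$ or $\mathcal E_2$.} Suppose $Q$ is thin and $\mathcal E_1(Q)$ fails. Following the cluster out of $Q$ through $\ell$ cells, we find a regular cell, and hence a point $z$ as above in the cluster. The cells of $R_\ell$ met by $\mathcal C_\ell$ form a connected set $\mathcal A$ of size at least $\ell$. It is not bad, so $|\mathcal A|\eta\eta'/4\le\Lambda\ell$.

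For $c\in\mathcal A$, either $u$ vanishes somewhere in $c$ or $c\subset\mathcal C_\ell$. So the maximum $u^*_c$ of $|u|$ on $c$ and its neighbours is at most $y_c$ plus the content of $\mathcal C_\ell\cap c$. Hence $\sum_{\mathcal A}(1+u^*_c)\le C_\Lambda\ell$. With $C_2=4C_\Lambda$, at most $\ell/4$ steps fail to be narrow. No step stops the cluster, since it leaves $Q^+$. Thus $\mathcal E_2(Q)$ holds.

If all boxes of $\mathcal S$ are thin, one of the two events holds for at least half of them. A union bound over subsets proves the lemma.
\end{proof}

\begin{proposition}\label{decay}
In the ground state of the fixed chain,
\[
0\le\av{u_i(0)u_j(t)}\le C\max_l\av{U_l^4}^{1/2}\,e^{-c(|i-j|+|t|)} .
\]
\end{proposition}

\begin{proof}
Suppose the cluster $\mathcal C$ of a given point has diameter at least $\rho\ge6\ell$. The outer boundary of the boxes it meets is a contour with $n\ge\rho/\ell$ edges. There are at most $C^n$ such contours. Each edge separates a box $Q$ met by $\mathcal C$ from a box $Q'$ avoided by it. For each contour, select at least $n/400$ edges with disjoint $Q^+$.

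The probability that half of the selected boxes are thin is at most $2^n\delta^{n/800}$. Otherwise there is a set $\mathcal S$ of at least $n/800$ selected boxes such that $\mathcal C$ has content at least $\Lambda\ell$ in each $Q^+$ and avoids each $Q'$. Consider
\[
Z=\frac{\varepsilon_1}\ell\sum_{Q\in\mathcal S}\Big(\int_{Q^+}u-25\int_{Q'}u\Big),
\]
where the integrals include the sum over lines. Write $Z=\sum h_BX_0(B)$. On each $Q^+$, the function $h$ has sum zero and is $O(\varepsilon_1/\ell)$. It is therefore the divergence of a flow within $Q^+$ of size $O(\varepsilon_1)$. So $h$ is admissible for a small $\varepsilon_1$ independent of $\ell$ and $\Lambda$, and Lemma~\ref{resp} gives $\av{e^Z}\le e^{C|\mathcal S|}$.

On the event just described, averaging $e^Z$ over the cluster signs gives at least $\cosh(\varepsilon_1\Lambda|\mathcal S|)$. That event thus has probability at most $2e^{(C-\varepsilon_1\Lambda)|\mathcal S|}$. Choose $\Lambda$ large, $\delta$ small, and then $\ell$ by Lemma~\ref{thin}. Summing over contours and subsets gives $\mathbb P(\operatorname{diam}\mathcal C\ge\rho)\le Ce^{-c\rho}$.

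Finally, $\av{u_i(0)u_j(t)}$ is the expectation of $|u_i(0)u_j(t)|$ on the event that the two points are connected. Apply Cauchy--Schwarz and let the time interval grow.
\end{proof}

\subsection{Ground state energy and energy gap}\label{gap}

\emph{The pinned phase.} Let $\hbar<\hbar_c$. We pass to the full gap by Simon's argument \cite{Simon}. If $f$ is $1$-Lipschitz, both $\sum_iu_i\pm f$ are increasing. The FKG inequality for the ferromagnetic path measure gives
\[
\operatorname{Cov}\big(f(u(0)),f(u(t))\big)\le\sum_{i,j}\av{u_i(0)u_j(t)} .
\]
By Proposition~\ref{decay}, the right side decays in $t$ at a rate independent of $N$. Lipschitz functions are dense, so $\Delta_N\ge c$.

The gap means that $\operatorname{Var}f\le\hbar^2\av{|\nabla f|^2}/(2\Delta_N)$. Taking $f=U_i$ and then $f=U_i^2$ bounds $\av{U_i^4}$ uniformly in $N$. Propositions~\ref{entropy} and~\ref{decay} now give (i).

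\medskip
\emph{The sliding phase.} Let $\hbar>\hbar_c$. For the fixed chain, or the free chain on periodic functions, let $\hbar\Omega_\alpha$ be the excitation energies. The velocities of the stationary paths have spectral density $\hbar\Gamma(\omega)$, where
\[
\Gamma_{ij}(\omega)=\delta_{ij}-\frac2\hbar\sum_{\alpha>0}\av{0|P_i|\alpha}\av{\alpha|P_j|0}\frac{\Omega_\alpha}{\Omega_\alpha^2+\omega^2}
=\int\frac{\omega^2\,d\mu_{ij}(\Omega)}{\omega^2+\Omega^2}.
\]
The matrix measure $\mu$ is positive, with total mass the identity. It has atoms at the $\Omega_\alpha$ and, for the free chain, at $0$. Write $\Gamma$ for the fixed chain and $\Gamma^0$ for the free one. Lemma~\ref{ineq} gives $\Gamma\le\Gamma^0$, and shows that $\hbar\Gamma$ increases with $\hbar$. Second-order perturbation theory for $M_N$ gives
\[
\frac1N\sum_{i,j}\Gamma^0_{ij}(\omega)\ge\frac N{M_N}\ge\frac{\hbar_*^2}{\hbar^2}\ge\gamma>0,
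\]
uniformly for Planck constants in $[\hbar_c,\hbar]$.

We claim that, with the same uniformity,
\begin{equation}\label{trace}
\Tr\Gamma^0(\omega)\ge cN\omega\qquad(0<\omega\le1).
\end{equation}
Write $\Gamma^0(\omega)=\omega\int_0^\infty e^{-\omega s}G(s)\,ds$ with $G(s)=\int\cos(\Omega s)\,d\mu$. Then $\|G(s)\|\le1$, and $G_{ij}(s)=(i/\hbar)\av{[P_j,U_i(s)]}$ in real time.

We have the Lieb--Robinson bound $|G_{ij}(s)|\le e^{Cs-|i-j|}$; compare \cite{NRSS}. Indeed, translate the initial $U_j$ and compare the two solutions of $\ddot U_i=U_{i+1}-2U_i+U_{i-1}-K\sin U_i$, with free ends. Since $\|\sin U-\sin U'\|\le\|U-U'\|$, Gronwall's inequality with weights $e^{|i-j|}$ gives the bound.

Truncating the integral at $s=C/\omega$, we see that $\Gamma^0(\omega)$ is within $\gamma/8$ in norm of a band matrix of width $R\le C/\omega$. Divide the chain into intervals $I$ of length $n=\lceil16R/\gamma\rceil$, the last possibly shorter. Each cut changes the sum of the entries of the band matrix by at most $4R$. Hence
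\[
\frac{\gamma N}2\le\sum_I\sum_{i,j\in I}\Gamma^0_{ij}(\omega)\le n\Tr\Gamma^0(\omega),
\]
which proves \eqref{trace}.

The ground state energy transfers this bound to fixed ends. By the Hellmann--Feynman formula,
\begin{equation}\label{HF}
\int_0^\infty\Tr(\Gamma^0-\Gamma)\,d\omega=\pi\,\partial_\hbar(E_N-E_N^0).
\end{equation}
Moreover $0\le E_N-E_N^0\le\hbar$ for $N\ge2$. For the upper bound, multiply the free ground state by $e^{-(U_1^2+U_N^2)/2\hbar}$. The excess energy of this trial state is its expectation of $U_1^2+U_N^2$, which is at most $\hbar$ by Lemma~\ref{ineq}.

By the mean value theorem, \eqref{HF} is at most $\pi\hbar/(\hbar-\hbar_c)$ at some Planck constant in $[\hbar_c,\hbar]$, which may depend on $N$. Use \eqref{trace} there, and then the monotonicity of $\hbar\Gamma$. At the given $\hbar$ we obtain
\begin{equation}\label{shell}
\int_w^{2w}\Tr\Gamma(\omega)\,d\omega\ge cNw^2-C\qquad(0<w\le\tfrac12).
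\end{equation}

Now $\sigma_N^2=(\hbar/\pi N)\int_0^\infty\omega^{-2}\Tr\Gamma\,d\omega$. Summing \eqref{shell} over dyadic $w\ge C'N^{-1/2}$, with $C'$ large, gives $\sigma_N^2\ge c\ln N$. Together with \eqref{mom} and Proposition~\ref{entropy}, this proves both growth laws in (ii).

Comparison with the harmonic chain gives $\Tr\Gamma(\omega)\le CN\omega$. With $\Omega_1=\Delta_N/\hbar$, the spectral representation yields
\[
\Tr\Gamma(\omega)\le2(\omega/\Omega_1)^2\Tr\Gamma(\Omega_1)\le CN\omega^2/\Omega_1 .
\]
Inserting this in \eqref{shell} at $w=C'N^{-1/2}$ gives $\Delta_N\le CN^{-1/2}$. This completes (ii).

\subsection{Phase transition line}\label{line}

We use one result on roughening \cite{FS,AHPS}. Give integer heights on a square in $\mathbb Z^2$, with zero boundary values, the weight $\exp[-\beta\sum_e(\nabla_em)^2]$. For $\beta=\frac13\ln2$, the variance at the centre diverges with the size of the square. This value of $\beta$ is from \cite{AHPS}.

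\begin{proposition}\label{rough}
There is an absolute constant $C_0$ such that $\hbar/\sqrt{M_1}\ge C_0$ implies $\sup_{N,i}\av{U_i^2}=\infty$.
\end{proposition}

\begin{proof}
Divide time into intervals $[t_0,t_0+\tau]$. On each, replace $(u_{i+1}(t)-u_i(t))^2$ by the larger form
\[
3(u_{i+1}(t_0)-u_i(t_0))^2+3(u_i(t)-u_i(t_0))^2+3(u_{i+1}(t)-u_{i+1}(t_0))^2 .
\]
Also constrain each $u_i(t_0)$ to $2\pi\mathbb Z$. Both operations are stiffenings. The result is an integer height model with weight $\exp[-6\pi^2(\tau/\hbar)m^2]$ for a spatial difference $m$ and weight $w_\tau(m)$ for a temporal difference $m$. Here $w_\tau(m)$ is the kernel, between $0$ and $2\pi m$, of
\[
\exp\big[-\tau\big(\tfrac12P^2-K\cos U-E_1^0+3U^2\big)/\hbar\big].
\]

Put $s=6\pi^2/(\beta\hbar)$. Suppose that some $\tau\le1/s$ has $w_\tau(1)\ge(1-2\eta)w_\tau(0)$. Lemma~\ref{ineq} then gives
\[
(1-2\eta)^{m^2}\le w_\tau(m)/w_\tau(0)\le1 .
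\]
As $\eta\to0$, the sequence $e^{-\beta m^2}w_\tau(0)/w_\tau(m)$ tends in $\ell^1$ to $e^{-\beta m^2}$, whose Fourier series is strictly positive. So the sequence is positive definite once $\eta$ is below an absolute constant. Multiplying by it on temporal edges, and raising the spatial coupling to $\beta$, is a further stiffening. It produces the rough model above, so the variance is unbounded.

It remains to find $\tau$. Consider the ground state diffusion of one free particle, whose variance grows at rate $\hbar/M_1$. Its successive visits to distinct points of $2\pi\mathbb Z$ form a simple random walk, with mean step duration $4\pi^2M_1/\hbar$. By the strong Markov property, the ratio
\[
\int_0^\infty e^{-s\tau}w_\tau(1)\,d\tau\Big/\int_0^\infty e^{-s\tau}w_\tau(0)\,d\tau
\]
is the probability of reaching $0$ from $2\pi$ when killed at rate $s+3u^2/\hbar$. The walk leaves $(0,2\pi k)$ after $k-1$ steps on average, and through the upper end with probability $1/k$. So the ratio is at least $1-\eta$, where
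\[
\eta=\frac1k+4\pi^2k\Big(\frac{6\pi^2}\beta+12\pi^2k^2\Big)\frac{M_1}{\hbar^2}.
\]
This is as small as required if $k$ and then $C_0$ are large. Since $w_\tau(0)$ decreases with $\tau$, more than half of the denominator comes from $\tau\le1/s$. As $w_\tau(1)\le w_\tau(0)$ always, some $\tau\le1/s$ has $w_\tau(1)\ge(1-2\eta)w_\tau(0)$.
\end{proof}

By (i), $\hbar<\hbar_c$ therefore forces $\hbar/\sqrt{M_1}<C_0$. Since $M_1\to1$ as $\hbar\to\infty$, $\hbar_c$ is finite. At $\hbar_c$, continuity gives
\[
8\pi\le\hbar_*\le\hbar/\sqrt{M_1}\le C_0 .
\]

Let $\psi$ be the periodic one-particle ground state. The formula of Lifson and Jackson \cite{LJ} for a periodic diffusion reads
\[
M_1=\pi^{-2}\int_0^\pi\psi^2\int_0^\pi\psi^{-2}.
\]
As $\psi$ is not constant, $M_1>1$, and so $\hbar_c>8\pi$.

The width $W$ of the lowest one-particle band is the minimum of $\frac{\hbar^2}2\int_0^\pi f'^2\psi^2/\int_0^\pi f^2\psi^2$ over functions with $f(\pi)=0$. By Muckenhoupt's form of Hardy's inequality \cite{Muck}, $\hbar^2/2W$ lies between one and four times
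\[
\sup_x\int_0^x\psi^2\int_x^\pi\psi^{-2}.
\]
Since $\psi$ decreases on $[0,\pi]$, the choice $x=\pi/2$ shows that this supremum lies between $\pi^2M_1/4$ and $\pi^2M_1$. Thus $W\asymp\hbar^2/M_1$, and
\[
W\asymp1\quad\text{along the whole transition line,}
\]
with absolute constants.

Put $g=\sqrt K/\hbar$. The one-particle equation is Mathieu's equation with parameter $4g^2$. We have $W\asymp\hbar^2$ for $g\le1$, and $W\asymp\hbar^2g^{3/2}e^{-8g}$ for $g\ge1$ by \cite[Eq.~28.8.2]{DLMF}, again with absolute constants. On the transition line at large $K$, this forces $g\to\infty$ and $Kg^{-1/2}e^{-8g}\asymp1$. Hence $8g=\ln K-\frac12\ln\ln K+O(1)$. This proves (iii) and the theorem. \qed

\section{Summary}

The commensurate quantum FK chain has one pinned--sliding transition for each $K>0$. The entanglement, the coordinate fluctuations, the energy gap and the effective mass all change behaviour at the same point, and $\hbar_*$ jumps there from $0$ to at least $8\pi$. Up to a constant factor, the transition line is a level curve of the one-particle band width.

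For $K=5$ the chain remains pinned and gapped beyond $\hbar=8\pi\approx25.1$. The features seen in \cite{Ma} near $\hbar=13$ therefore do not mark the depinning of the infinite chain.

We have not determined the exact value of $\hbar_c$ at finite $K$, nor the behaviour of the fixed chain exactly at $\hbar_c$. In the sliding phase the gap is expected to be of order $1/N$, while we prove only $O(N^{-1/2})$.

\end{document}
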